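\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Po{\operatorname{Po}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm i}
\newcommand\dto{\overset{\mathrm d}{\longrightarrow}}
\newcommand\op{o_{\mathrm p}}
\newcommand\Op{O_{\mathrm p}}
\newcommand\gnd{G(n,\mathbf d)}
\newcommand\ggnd{G^*(n,\mathbf d)}
\newcommand\bX{\overline X}
\newcommand\gib[1]{\langle #1\rangle}
\newcommand\indic[1]{\mathbf 1\{#1\}}

\title[Central limit theorems without correlation decay]
{Random graphs with given vertex degrees: central limit theorems without correlation decay}
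\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider sparse random graphs with a given degree sequence and continuous random weights. We prove asymptotic normality of the maximum weight of an independent set, of the maximum weight of a cut, and of the free energy and ground state energy of the diluted spin glass. If a positive fraction of the degrees are 1 or 2, the same holds for the free energies of the unweighted hard-core and antiferromagnetic Potts models. The degrees need essentially only a finite second moment, and the results hold also for $G(n,c/n)$. There is no restriction on the average degree or the temperature. We show too that the optimal solutions and Gibbs samples have local weak limits. Finally, every invariant of a random regular graph that is Lipschitz under switchings has variance $o(n)$.
\end{abstract}

\maketitle

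\section{Introduction}\label{S:intro}

Let $\gnd$ be uniformly distributed on the simple graphs with vertex set $[n]$ and degree sequence $\mathbf d=(d_i)_1^n$. Let $\ggnd$ be the multigraph given by the configuration model of Bollob\'as \cite{Boll}. We study the fluctuations of parameters of these graphs as $n\to\infty$, when the degrees have bounded second moment.

Janson \cite{Jswitch} showed that a graph asymptotically equivalent to $\gnd$ is obtained from $\ggnd$ by $\Op(1)$ switchings. For a parameter that changes little under a switching, it is therefore enough to prove a central limit theorem for $\ggnd$. This leaves the question of which such parameters satisfy one. The most prominent examples are optimal values, such as those of independent sets and cuts, and logarithms of partition functions. A martingale argument shows that their fluctuations are $O(\sqrt n)$, see \cite{Wormald}. For many of them the interpolation method gives a law of large numbers at every average degree, see Bayati, Gamarnik and Tetali \cite{BGT} and Salez \cite{Salez}.

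Much less is known about limit distributions. Local statistics and the size of the giant component are asymptotically normal \cite{BR,Jnormal}. Cao \cite{Cao} treats optimization problems on $G(n,c/n)$ that have long-range independence, meaning that the optimal solution near a vertex is almost determined by a bounded neighbourhood. There are also central limit theorems for the matching number \cite{GKSS} and, recently, for maximum weight matchings with given degrees \cite{JLS}. Partition functions have been treated in the replica symmetric regime, see e.g.\ \cite{GT2,Charting,twoSAT}.

For independent sets and cuts, correlation decay of this kind is lost when the degrees grow. With exponential weights, for example, it holds for independent sets in $G(n,c/n)$ only up to $c=2e$ \cite{GNS}. At large degrees and low temperatures, replica symmetry breaking is predicted. In that regime Chen, Dey and Panchenko \cite{CDP} proved a central limit theorem for Gaussian spin glasses on the complete graph with an external field, using the Parisi formula. For sparse graphs, physicists expect Gaussian fluctuations of order $\sqrt n$ when the weighted graph is locally inhomogeneous, and smaller fluctuations when it is not; see Parisi and Rizzo \cite{PR}. We know of no earlier proof of asymptotic normality for these sparse models in this regime.

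In the present paper we prove central limit theorems that hold at all densities and temperatures. We also prove that on random regular graphs, the fluctuations of any Lipschitz invariant are $o(\sqrt n)$. No description of the low temperature phase is needed. The proof has three steps.

First, we expose a small fraction $t$ of the edges, so that the exposed graph is subcritical. A switching argument shows that the operators ``keep a fraction $t$ and resample the rest'' form an approximate semigroup. It follows that the fluctuations of order $\sqrt n$ are determined by what happens for small $t$.

Secondly, we perturb the model inside the small exposed components. Interpolation compares the perturbations by $+\eps$ and by $-\eps$ with a perturbation by random signs, which has no first order effect. Hence the limiting free energy is differentiable in $\eps$, and all local statistics of the solution converge.

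Thirdly, the mean effect of a switching is recovered from such local statistics, by integration or analytic continuation. This gives the variance of the exposure martingale for small $t$, and a differential equation for the characteristic function.

\begin{remark}
The interpolation method is due to Guerra and Toninelli \cite{GT1} and, for sparse models, Franz and Leone \cite{FL}. Lemma~\ref{Linter} and its proof are essentially from \cite{BGT,Salez}. That differentiability of a free energy implies self-averaging is classical. The use of partially resampled copies for normal approximation and for variance bounds follows Chatterjee \cite{Ch08,Ch14}, see also \cite{CDP}. The principle that noise stability and symmetry force a dependence on small subgraphs is in the spirit of Friedgut \cite{Friedgut} and Benjamini, Kalai and Schramm \cite{BKS}.
\end{remark}

\begin{remark}
At zero temperature we need continuous weights. In particular, we do not prove asymptotic normality of the unweighted independence number of $G(n,c/n)$. We also obtain no rate of convergence and no closed formula for the variance.
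\end{remark}

Section~\ref{Smain} contains the statements and Sections~\ref{Sexp}--\ref{Spf2} the proofs. Section~\ref{Sapp} gives some special cases.

\section{Notation and main results}\label{Smain}

\subsection{Some notation}
Limits are as $n\to\infty$ unless we say otherwise. We write $C$ for constants that do not depend on $n$, and use $\Op$ and $\op$ in the usual sense. Let $N:=\sum_i d_i$, which is even, and let $D_n$ be the degree of a uniformly random vertex. We assume
\begin{equation}\label{deg}
D_n\dto D,\qquad \E D_n^2\to\E D^2<\infty,\qquad \P(D\ge2)>0,
\end{equation}
and write $p_k:=\P(D=k)$. Then $N=\Theta(n)$ and $\max_i d_i=o(\sqrt n)$.

A \emph{configuration} is a perfect matching of the $N$ half-edges, and $\ggnd$ is defined by a uniformly random one. A \emph{switching} replaces two pairs $aa'$, $bb'$ by $ab$, $a'b'$. We use three known facts, all valid under \eqref{deg}.
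\begin{enumerate}
\item[(K1)] $\liminf\P(\ggnd\text{ is simple})>0$ \cite{Jsimple}.
\item[(K2)] There is a coupling such that, with probability $1-o(1)$, $\gnd$ is obtained from $\ggnd$ by $\Op(1)$ switchings \cite[Theorems 2.1 and 3.2]{Jswitch}.
\item[(K3)] $\ggnd$ converges locally in probability to the Galton--Watson tree whose root has degree $D$ and whose other vertices have the size-biased degree \cite[Chapter 4]{Hofstad}.
\end{enumerate}

\subsection{The models}
A model on a multigraph $G$ has a set of \emph{states} $\sigma=(\sigma_v)_v$ and a set of \emph{sites}, which are either the vertices or the edges. Each site $j$ has a variable $x_j(\sigma)$, with two possible values in $[-1,1]$, and a weight $w_j$. Given $G$, the weights are independent with a common distribution $\nu$. Let
\begin{equation}\label{X}
H(\sigma):=\sum_j w_jx_j(\sigma),\qquad
X=X(G):=\frac1\beta\log\sum_\sigma e^{\beta H(\sigma)},
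\end{equation}
where $0<\beta\le\infty$, and $X:=\max H$ if $\beta=\infty$. A \emph{Gibbs sample} is a state chosen with probability proportional to $e^{\beta H}$, and $\gib\cdot$ is the corresponding mean. For $\beta=\infty$ it is a maximizer. In our models the vector $x=(x_j)$ of a maximizer is a.s.\ unique.

We say that $\nu$ is \emph{diffuse on} an interval $I$ if it has a finite second moment and a density that is positive on $I$ and zero elsewhere. Fix $0<b\le\infty$ and $q\ge2$. We consider five models.
\begin{enumerate}
\item[(M1)] \emph{Maximum weight independent set.} The states are the $\sigma\in\{0,1\}^V$ with $\sigma_u\sigma_v=0$ for every edge $uv$. The sites are the vertices, $x_v=\sigma_v$, $\beta=\infty$, and $\nu$ is diffuse on $I=(0,b)$.
\item[(M2)] \emph{Weighted $q$-cut.} Here $\sigma\in[q]^V$, the sites are the edges, $x_{uv}=\indic{\sigma_u\ne\sigma_v}$, $\beta\le\infty$, and $\nu$ is diffuse on $I=(0,b)$.
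\item[(M3)] \emph{Spin glass.} Here $\sigma\in\{\pm1\}^V$, the sites are the edges, $x_{uv}=\sigma_u\sigma_v$, $\beta\le\infty$, and $\nu$ is symmetric and diffuse on $I=(-b,b)$.
\item[(M4)] \emph{Hard-core model.} As (M1), but with $\beta=1$ and $w_v=\log\lambda$ for a constant $\lambda>0$.
\item[(M5)] \emph{Antiferromagnetic Potts model.} Here $\sigma\in[q]^V$, the sites are the edges, $x_{uv}=-\indic{\sigma_u=\sigma_v}$, $\beta<\infty$ and $w_{uv}=1$.
\end{enumerate}

\subsection{Main results}
Our main result is the following. It is proved, together with the next one, in Section~\ref{Spf1}.

\begin{theorem}\label{T1}
Assume \eqref{deg}, and consider one of \textup{(M1)--(M5)}. For \textup{(M4)} and \textup{(M5)}, assume also $p_1+p_2>0$. Then there exists $\gamma^2\ge0$, depending only on the model and the distribution of $D$, such that for both $\gnd$ and $\ggnd$,
\begin{equation}\label{clt}
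\frac{X-\E X}{\sqrt n}\dto N(0,\gamma^2),\qquad \frac{\Var X}{n}\to\gamma^2 .
\end{equation}
For \textup{(M1)--(M3)}, $\gamma^2>0$.
\end{theorem}

\begin{theorem}\label{T2}
For every $c>0$ and each of \textup{(M1)--(M5)}, \eqref{clt} holds for $G(n,c/n)$, with some $\gamma^2>0$.
\end{theorem}

The proofs rest on a result about the solutions themselves. Let $T$ be a finite tree with a prescribed degree at each vertex. An \emph{embedding} of $T$ is a labelled copy of $T$ in $G$ whose vertices have the prescribed degrees in $G$.

\begin{theorem}\label{T3}
Consider one of \textup{(M1)--(M5)} on $G(n,c/n)$, or on $\gnd$ or $\ggnd$ with \eqref{deg}, and take a Gibbs sample. For every such tree $T$ and every bounded measurable function $g$,
\[
\frac1n\sum_{\text{embeddings of }T} g(w|_T,x|_T)
\]
converges in probability to a constant. If $\beta<\infty$, then $x|_T$ may be replaced by $\sigma|_T$.
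\end{theorem}

Taking $T$ to be a ball, we see that the graph together with its weights and its optimal solution, or Gibbs sample, converges locally in probability.

In a regular graph without weights, almost all neighbourhoods are the same. The martingale bound is then never sharp.

\begin{theorem}\label{T4}
Fix $d\ge2$ and $L<\infty$. Let $f_n$ be an isomorphism invariant real function of $d$-regular multigraphs on $n$ vertices that changes by at most $L$ under a switching. Then $\Var f_n=o(n)$, both for the uniform simple $d$-regular graph and for the configuration model.
\end{theorem}

Theorems~\ref{T3} and~\ref{T4} are proved in Section~\ref{Spf2}.

\section{The exposure process}\label{Sexp}

\subsection{Marks}
We first discretize the weights. In (M1)--(M3), fix a partition of $I$ into finitely many intervals of positive length. The \emph{mark} of a site is the interval containing its weight. In (M4) and (M5) there are no marks. Let $\omega$ be the configuration with its marks, and let $\bX:=\E(X\mid\omega)$. Constants may depend on the partition. Since $X$ is 1-Lipschitz in each weight, the Efron--Stein inequality gives
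\begin{equation}\label{coarse}
\E(X-\bX)^2\le (n+N)\,\E\Var(w\mid\text{mark of }w).
\end{equation}
The last factor is arbitrarily small for a suitable partition.

We say that $f(\omega)$ is \emph{$L$-Lipschitz} if it changes by at most $L$ when one mark is changed, and when a switching is made and the two new edges are given arbitrary marks.

Adding an edge changes $X$ by at most the weight of an endpoint in (M1), by at most $\log(1+\lambda)$ in (M4), and by at most the absolute value of its weight in the other models. Thus $\bX$, which is defined for every marked multigraph, changes by $O(1)$ when an edge or an isolated vertex is added, or a mark is changed. In particular, $\bX$ is $O(1)$-Lipschitz.

\subsection{Exposing the items}
The \emph{items} of $\omega$ are its edges, with their marks if any, and in (M1) also the vertex marks. Give the items independent uniform times in $[0,1]$, and let $F_t$ be the set of items with time at most $t$.

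Let $F$ be a possible value of $F_t$. A half-edge is \emph{free} if it is not in an edge of $F$. A \emph{completion} of $F$ is obtained by matching the free half-edges uniformly and then sampling all weights independently, conditioned on the marks in $F$. Write $f(F)$ for the mean of $f(\omega)$ in a completion. Then $f(F_t)$ is a martingale. For an item $z$ that can be added to $F$, let
\[
\nabla_zf:=f(F+z)-f(F).
\]

Suppose that $z$ is an edge $ab$. If a completion of $F$ contains $aa'$ and $bb'$, switch them to $ab$ and $a'b'$. Give $ab$ the mark of $z$ and $a'b'$ a fresh mark. (If $ab$ is already present, just change its mark.) By symmetry, the result is a completion of $F+z$. Hence $|\nabla_zf|\le L$ for $L$-Lipschitz $f$. This bound is obvious when $z$ is a vertex mark.

The Markov process $F_t$ jumps from $F$ to $F+z$ at rate
\[
r_t(F,z):=\P(\text{a completion of $F$ contains }z)/(1-t).
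\]
Since $\sum_zr_t(F,z)\nabla_zf=0$, we have for all $f$ and $g$
\begin{equation}\label{cov}
\frac{d}{dt}\E\bigl[f(F_t)g(F_t)\bigr]=\E\sum_z r_t(F_t,z)\,\nabla_zf\,\nabla_zg .
\end{equation}
The expected total rate equals the number of items. Consequently, if $f$ is $L$-Lipschitz,
\begin{equation}\label{tail}
\E f^2-\E f(F_t)^2\le L^2(n+N)(1-t).
\end{equation}
Taking $t=0$ gives $\Var f=O(n)$.

\subsection{Reduction to small times}
Define $T_tf:=\E\bigl(f(F_t)\mid\omega\bigr)$. Thus $T_tf(\omega)$ is the mean of $f$ when each item of $\omega$ is kept with probability $t$ and the rest is resampled. We have
\begin{equation}\label{Tt}
\E[g\,T_tf]=\E\bigl[f(F_t)g(F_t)\bigr],
\end{equation}
so $T_t$ is a self-adjoint operator on $L^2$ with spectrum in $[0,1]$.

\begin{lemma}\label{Lsemi}
If $f$ is $L$-Lipschitz, then $|T_t^kf-T_{t^k}f|\le CLk\log n$ for all $\omega$, all $t\in[0,1]$ and all $k\ge1$.
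\end{lemma}

\begin{proof}
Let $M$ be the matching in $\omega$, and perform $k$ rounds of resampling. Each original item survives all rounds with probability $t^k$, independently of the others. Condition on the set of survivors. Let $A$ be the set of half-edges not in a surviving edge, and let $M'$ be the final matching of $A$. Given $M'$, all marks except those of the survivors are fresh and independent. The distribution of $M'$ is invariant under the group $\mathcal G$ of permutations of $A$ that preserve $M$.

The union of $M$ and $M'$ on $A$ consists of alternating cycles, where a common edge counts as a cycle. In each round, some cycles are broken into paths, whose ends are then matched uniformly. Match them one pair at a time. When $j$ paths remain, the next pair closes a cycle with probability $1/(2j-1)$. Hence the expected final number of cycles on $A$ is $O(k\log n)$.

As long as there are at least two cycles, choose uniformly two edges of $M'$ in different cycles and switch them at random, with fresh marks. This merges the two cycles and preserves the invariance under $\mathcal G$. The group $\mathcal G$ is transitive on the matchings that form a single cycle with $M$ on $A$. So we end with a uniformly random such matching, after an expected number $O(k\log n)$ of switchings.

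The same argument applies to a single round with parameter $t^k$, and leads to the same final distribution. The result follows.
\end{proof}

\begin{lemma}\label{Lsmall}
Let $f_n$ be $L$-Lipschitz, and let $Z:=(f_n-\E f_n)/\sqrt n$. For any $t_0,\eta>0$, there are finitely many $t_k\in(0,t_0)$ and real $c_k$, not depending on $n$, such that
\[
\limsup_{n\to\infty}\Bigl\|Z-\sum_kc_kT_{t_k}Z\Bigr\|_2\le\eta .
\]
\end{lemma}

\begin{proof}
By \eqref{tail} and \eqref{Tt}, $\|Z\|_2\le C$ and
\[
\|Z-T_tZ\|_2^2\le\E[Z(Z-T_tZ)]\le C(1-t).
\]
Fix $t\in(0,1)$ such that $\|Z-T_tZ\|_2\le\eta/2$, and then $m$ such that $t^m<t_0$. The polynomials $P_j(y):=y\bigl(1-(1-y^m)^j\bigr)$ converge to $y$ uniformly on $[0,1]$. By the spectral theorem, $\|T_tZ-P_j(T_t)Z\|_2\le\eta/2$ for some fixed $j$. Only powers $T_t^k$ with $k>m$ occur in $P_j(T_t)$, and Lemma~\ref{Lsemi} gives $T_t^kZ=T_{t^k}Z+o(1)$.
\end{proof}

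\subsection{Blocks}\label{Sblocks}
Let
\[
t_0:=\min\bigl\{1,\ \E D/\E [D(D-1)]\bigr\},
\]
and fix $t\in(0,t_0)$ until the end of Section~\ref{Slocal}.

A \emph{block} is a connected multigraph with some free half-edges attached, and with marks as in $F_t$. (So in (M1) some vertices are marked, and in (M2) and (M3) all edges are.) Its \emph{type} $\tau$ is its isomorphism class. Its \emph{size} $|\tau|$ is the number of vertices plus the number of half-edges, free or not. A block is \emph{typical} if it is a tree and each degree $k$ in it, counting free half-edges, has $p_k>0$.

A \emph{system} $F$ is a finite disjoint union of blocks with an even number of free half-edges. Completions are defined as above. Let $|F|$ be the total size of $F$, and $N_\tau(F)$ its number of blocks of type $\tau$.

By (K3), $N_\tau(F_t)/n$ converges in probability to a number $\pi_\tau$, which is positive if and only if $\tau$ is typical. Since $t<t_0$, percolation with parameter $t$ on the limiting tree has only finite clusters. Hence $\sum_\tau|\tau|\pi_\tau=1+\E D=\lim|F_t|/n$. Call a deterministic sequence of systems $F_n$ \emph{admissible} if
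\begin{equation}\label{adm}
\sum_\tau|\tau|\,\bigl|N_\tau(F_n)/n-\pi_\tau\bigr|\to0 .
\end{equation}
By Scheff\'e's argument, the random system $F_t$ satisfies \eqref{adm} in probability. Thus a limit that holds along every admissible sequence holds in probability for $F_t$.

We do not require that $F_n$ has exactly $n$ vertices. In particular, admissibility is not affected by adding or removing a fixed set of blocks, as long as the number of free half-edges stays even.

\section{Local statistics of the solution}\label{Sself}

We begin with the interpolation inequality, in a form that allows blocks. Let $M_A$ denote a uniformly random perfect matching of a set $A$.

\begin{lemma}\label{Linter}
Let $A$ and $B$ be disjoint sets of even sizes, let $m:=|A|+|B|$, and let $f$ be a function of the partial matchings of $A\cup B$. Suppose that for every partial matching $M$ there are a number $c$ and a positive semidefinite matrix $K$, with $|c|\le L$ and $|K(a,b)|\le L$, such that
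\begin{equation}\label{psd}
f(M+ab)-f(M)=c-K(a,b)
\end{equation}
for all distinct unmatched $a,b$. Then
\[
\E f(M_A\cup M_B)\le\E f(M_{A\cup B})+CLm^{2/3}.
\]
\end{lemma}

\begin{proof}
Let $\Psi(i,j,l)$ be the mean of $f$ over the matchings with $i$ edges in $A$, $j$ edges in $B$, and $l$ edges between $A$ and $B$. Adding a uniformly random edge of one of the three kinds to a uniform such matching gives again a uniform matching. Thus $\Psi$ changes by at most $2L$ when an argument changes by 1.

Let $s:=\lceil m^{2/3}\rceil$, and suppose that the sets $A'\subseteq A$ and $B'\subseteq B$ of unmatched elements both have size at least $s$. The quadratic form $K$ is nonnegative at the vector $\mathbf 1_{A'}/|A'|-\mathbf 1_{B'}/|B'|$, and the diagonal terms contribute $O(L/s)$. Hence
\begin{equation}\label{step}
\tfrac12\Psi(i+1,j,l)+\tfrac12\Psi(i,j+1,l)\le\Psi(i,j,l+1)+CL/s .
\end{equation}

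Condition on the triple $(i,j,l)$ of $M_{A\cup B}$. If $l<2s$, then $\Psi(i,j,l)$ is within $O(Ls)$ of $\Psi(|A|/2,|B|/2,0)=\E f(M_A\cup M_B)$, and we are done. Otherwise, first decrease $l$ by $2s$. Then repeatedly decrease $l$ by 1 and increase $i$ or $j$ by 1, with equal probabilities. The number of unmatched elements in $A$ is a simple random walk started at $2s$, and the total number of unmatched elements stays $4s$. Stop when $l=0$ or when the walk has moved a distance $s$.

By \eqref{step}, the mean of $\Psi$ increases by at most $CLm/s$ during the walk. By Kolmogorov's inequality, we stop with $l>0$ with probability at most $m/s^2$, and this case contributes an error $O(Lm\cdot m/s^2)$. If we stop with $l=0$, then $\Psi$ is within $O(Ls)$ of $\E f(M_A\cup M_B)$. All errors are $O(Lm^{2/3})$.
\end{proof}

Fix a typical type $\tau$, and a measurable function $g$, with $|g|\le1$, of the weights and the variables $x_j$ on $\tau$. If $\beta<\infty$, then $g$ may also depend on the spins on $\tau$. Identify each block $B$ of type $\tau$ with $\tau$ by some isomorphism, let $g_B$ be the value of $g$ on $B$, and let $S:=\sum_Bg_B$.

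\begin{lemma}\label{Lself}
There is a constant $s_g$ such that for every admissible sequence $F_n$, and a Gibbs sample in a completion of $F_n$, we have $S/n\to s_g$ in probability.
\end{lemma}

\begin{proof}
Give each block $B$ of type $\tau$ a coefficient $\eps_B\in[-1,1]$, and replace $H$ in \eqref{X} by $H+\sum_B\eps_Bg_B$. For a system $F$ with such coefficients, let $\Phi(F)$ be the mean of the perturbed $X$ in a completion. Write $F^\eps$ when all coefficients equal $\eps$.

\smallskip
\emph{Step 1: interpolation.}
Let $f(M)$ be the mean over the weights of the perturbed $X$, for the graph obtained by adding a partial matching $M$ of the free half-edges. We verify \eqref{psd}. Let first $\beta<\infty$. Adding an edge $uv$, with weight $w$ if the sites are edges, changes $\beta X$ by
\begin{align*}
&\log\bigl(1-\gib{\sigma_u\sigma_v}\bigr)&&\text{in (M1), (M4)},\\
&\beta w+\log\bigl(1-(1-e^{-\beta w})\gib{\indic{\sigma_u=\sigma_v}}\bigr)&&\text{in (M2)},\\
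&\log\cosh(\beta w)+\tfrac12\log\bigl(1-\tanh^2(\beta w)\gib{\sigma_u\sigma_v}^2\bigr)&&\text{in (M3)},\\
&\log\bigl(1-(1-e^{-\beta})\gib{\indic{\sigma_u=\sigma_v}}\bigr)&&\text{in (M5)}.
\end{align*}
Here $\gib\cdot$ refers to the perturbed model before the addition, and in (M3) we have averaged over the sign of $w$. The matrices $\gib{\sigma_u\sigma_v}$ and $\gib{\indic{\sigma_u=\sigma_v}}$ are positive semidefinite. By Schur's product theorem, so are their entrywise powers. Expanding the logarithms, we obtain the form \eqref{psd}. This form is preserved when we let $\beta\to\infty$ and when we average over the weights.

For independent sets, changing $\sigma_u$ from 1 to 0 changes the perturbed $H$ by at most $|w_u|+2$, so the entries of $K$ are at most $|w_u|+2+\beta^{-1}\log2$. In the other models, they and $|c|$ are at most $|w|$. After averaging, we thus have $L=O(1)$. Since $X$ is additive over disjoint unions, Lemma~\ref{Linter} gives, for arbitrary coefficients,
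\begin{equation}\label{super}
\Phi(F\cup F')\ge\Phi(F)+\Phi(F')-C(|F|+|F'|)^{2/3}.
\end{equation}

\emph{Step 2: the limit.}
For any two systems,
\begin{equation}\label{lip}
|\Phi(F^\eps)-\Phi(F'^{\eps})|\le C\sum_{\tau'}|\tau'|\,|N_{\tau'}(F)-N_{\tau'}(F')| .
\end{equation}
Indeed, in a completion of either system, delete the blocks that are not common to both, and match the released half-edges uniformly, leaving one out if their number is odd. By symmetry, the two results have the same distribution. The number of vertices and edges changed is bounded by a constant times the sum in \eqref{lip}.

Let $F_n$ and $F_n'$ be admissible. Let $kF_m$ be the union of $k:=\lfloor n/m\rfloor$ copies of $F_m$. Repeated halving in \eqref{super} gives $\Phi(kF_m^\eps)\ge k\Phi(F_m^\eps)-Ckm^{2/3}$. We compare $kF_m$ with $F'_n$ by \eqref{lip}, and let first $n\to\infty$ and then $m\to\infty$. This yields
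\[
\liminf_{n\to\infty}\Phi(F_n'^{\eps})/n\ge\limsup_{m\to\infty}\Phi(F_m^\eps)/m .
\]
Hence $\phi(\eps):=\lim\Phi(F_n^\eps)/n$ exists and is the same for all admissible sequences. It is convex, because the perturbed $X$ is convex in $\eps$. In particular, $\Phi(F_n^0\cup F_n^0)/n\to2\phi(0)$, since $F_n\cup F_n$ satisfies \eqref{adm} with $n$ replaced by $2n$.

\smallskip
\emph{Step 3: random signs.}
We claim that, as $\eps\downarrow0$,
\begin{equation}\label{nokink}
\phi(\eps)+\phi(-\eps)\le2\phi(0)+o(\eps).
\end{equation}
By \eqref{super}, the left-hand side is at most $\liminf\Phi(F_n^\eps\cup F_n^{-\eps})/n$. In this system, half of the $k=O(n)$ blocks of type $\tau$ have coefficient $\eps$ and the others have $-\eps$. By symmetry we may choose this half uniformly at random. Changing $O(\sqrt n)$ coefficients on average, we may instead take $\eps_B=\eps\zeta_B$, where the $\zeta_B$ are independent uniform signs, independent of the completion of $F_n\cup F_n$. It remains to bound the mean increase in $X$ caused by this perturbation.

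If $\beta<\infty$, then Jensen's inequality gives
\[
\E_\zeta\beta^{-1}\log\bigl\langle e^{\beta\eps\sum_B\zeta_Bg_B}\bigr\rangle\le\beta\eps^2k/2,
\]
and \eqref{nokink} follows.

Let $\beta=\infty$. Let $\mathcal X$ be the set of all vectors $x(\sigma)$, and let $\mathcal A$ consist of those with $H\ge X-2\eps k$. Every maximizer of the perturbed problem lies in $\mathcal A$. By the standard bound for a maximum of sub-Gaussian variables, the mean increase is at most
\begin{equation}\label{massart}
\eps\,\E\max_{x\in\mathcal A}\sum_B\zeta_Bg_B\le\eps\,\bigl(2k\,\E\log|\mathcal A|\bigr)^{1/2}.
\end{equation}
For $\alpha>0$, consider the distribution on $\mathcal X$ proportional to $e^{\alpha H}$, and let $h_j$ be the entropy of $x_j$ under it. Subadditivity of entropy gives
\[
\log|\mathcal A|+\alpha(X-2\eps k)\le\log\sum_{x\in\mathcal X}e^{\alpha H}\le\sum_jh_j+\alpha X .
\]
Unless $x_j$ is constant, the log-odds of its two values are $\alpha(w_j-y)$ or $2\alpha(w_j-y)$, where $y$ does not depend on $w_j$. Given the graph and the other weights, $w_j$ has one of finitely many distributions, each with a density. Thus $\E h_j\le r(\alpha)$ for a function $r$, not depending on $n$ or $j$, with $r(\alpha)\to0$ as $\alpha\to\infty$. Taking $\alpha=\eps^{-1/2}$, we find
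\[
\E\log|\mathcal A|\le Cn\bigl(r(\eps^{-1/2})+\eps^{1/2}\bigr).
\]
Hence \eqref{massart} is $o(\eps)\,n$, which proves \eqref{nokink}.

\smallskip
\emph{Step 4: conclusion.}
By convexity and \eqref{nokink}, $\phi$ is differentiable at 0. Let $X^\eps$ be the perturbed value in a completion of $F_n^\eps$. Its conditional mean given the matching is Lipschitz, and its conditional variance is $O(n)$ by the Efron--Stein inequality. So $\Var X^\eps=O(n)$, and $X^\eps/n\to\phi(\eps)$ in probability.

For an unperturbed Gibbs sample, and $\eps$ of either sign,
\[
\eps S\le X^\eps-X^0+\Op(1).
\]
This is obvious if $\beta=\infty$. Otherwise it follows from Markov's inequality and $\gib{e^{\beta\eps S}}=e^{\beta(X^\eps-X^0)}$. Dividing by $n$, and letting $n\to\infty$ and then $\eps\to0$ from both sides, we obtain the result with $s_g=\phi'(0)$.
\end{proof}

A \emph{pattern} is a fixed finite disjoint union of typical blocks.

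\begin{lemma}\label{Lpattern}
Let $\Gamma$ be a pattern, and let $g$ be a product of bounded functions as above, one for each block of $\Gamma$. There is a constant $c_g$ such that the following holds. If $F_n\cup\Gamma$ is admissible, and $Y_n$ is an isomorphism invariant function of the completed marked multigraph with $|Y_n|\le1$, then
\[
\E\bigl[Y_n\gib g\bigr]=c_g\E Y_n+o(1).
\]
\end{lemma}

\begin{proof}
By symmetry, we may replace the blocks of $\Gamma$ by distinct uniformly random blocks of the same types. There are $\Theta(n)$ blocks of each of these types, so choosing them independently instead gives an error $O(1/n)$. The mean of $g$ over the independent choices is a product of averages over blocks. By Lemma~\ref{Lself}, this product converges in probability to a constant.
\end{proof}

\section{The effect of a local change}\label{Slocal}

Fix a real number $\xi$, and define
\begin{equation}\label{Y}
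Y:=\exp\bigl(\ii\xi\bX/\sqrt n\bigr).
\end{equation}
This is an isomorphism invariant of marked multigraphs. It changes by $O(n^{-1/2})$ when a bounded number of vertices, edges and marks are changed.

\begin{lemma}\label{Llocal}
Under the assumptions of Theorem~\ref{T1}, let $\Gamma$ and $\Gamma'$ be patterns with the same vertices and the same free half-edges. Suppose either that they have the same degrees, or that $p_k>0$ for all $k$. Then there is a constant $\delta(\Gamma,\Gamma')$, not depending on $\xi$, with the following property.

Let $F_n\cup\Gamma$ be admissible. Let $\omega$ and $\omega'$ be completions of $F_n\cup\Gamma$ and $F_n\cup\Gamma'$ with the same matching of the free half-edges and the same weights outside the patterns. Then
\begin{equation}\label{local}
\E\bigl[Y(\omega)\bigl(\bX(\omega')-\bX(\omega)\bigr)\bigr]=\delta(\Gamma,\Gamma')\E Y(\omega)+o(1).
\end{equation}
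\end{lemma}

\begin{proof}
Let $Y_0$ be $Y(\omega)$ computed with some fixed marks on all sites of $\Gamma$. Then $Y(\omega)=Y_0+O(n^{-1/2})$. The same holds if $\Gamma$ is replaced by any fixed pattern with the same free half-edges, so Lemma~\ref{Lpattern} may be used with $Y_0$ for any such pattern. Since $\bX(\omega')-\bX(\omega)$ is bounded, we may replace $Y(\omega)$ by $Y_0$ in \eqref{local}. We may then replace $\bX$ by $X$, because $Y_0$ depends only on the matching and on the marks outside the pattern.

\smallskip
(i) \emph{Models \textup{(M1)--(M3)}.}
Let $\Gamma$ have $m$ sites. Let $X_\Gamma(y)$ be the value of $X$ when these sites have the weights $y\in\overline I{}^m$, and let
\[
\psi_n(y):=\E\bigl[Y_0\bigl(X_\Gamma(y)-X_\Gamma(0)\bigr)\bigr].
\]
Then $\psi_n(0)=0$, $\psi_n$ is 1-Lipschitz in each coordinate, and $\partial_j\psi_n(y)=\E[Y_0\gib{x_j}]$ for a.e.\ $y$. Let $Q\subseteq I^m$ be a box with each side inside one interval of the partition. We apply Lemma~\ref{Lpattern} to $\Gamma$ with the corresponding marks, and to the function $\indic{w\in Q}x_j$. This gives a constant $c_{Q,j}$ such that
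\begin{equation}\label{box}
\int_Q\partial_j\psi_n\,d\nu^m=c_{Q,j}\E Y_0+o(1).
\end{equation}

Every subsequence has a further subsequence along which $\E Y_0$ tends to some $\upsilon$ and $\psi_n$ tends locally uniformly to some $\psi$. The gradients then converge weak-$*$ in $L^\infty$, so $\int_Q\partial_j\psi\,d\nu^m=c_{Q,j}\upsilon$. Since $\nu$ has a positive density on $I$, these integrals determine the gradient of $\psi$ a.e., and hence $\psi$ itself. For $\xi=0$ this shows that $\psi_n$ converges to a function $\psi_\Gamma$ that does not depend on the sequence $F_n$. For general $\xi$ it shows that $\psi=\upsilon\psi_\Gamma$. Thus
\[
\psi_n(y)=\psi_\Gamma(y)\E Y_0+o(1).
\]

We integrate this over the distribution of the weights on $\Gamma$, using $|\psi_n(y)|\le\sum_j|y_j|$, and do the same for $\Gamma'$. Finally, $X_\Gamma(0)=X_{\Gamma'}(0)$. Indeed, zero weights amount to deleting the vertices of the pattern in (M1), and its edges in (M2) and (M3). Subtraction gives \eqref{local}.

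\smallskip
(ii) \emph{Models \textup{(M4)} and \textup{(M5)}.}
Now there are no weights to vary, and we use subdivided edges instead. Each edge $uv$ contributes a factor $A(\sigma_u,\sigma_v)$ to the partition function, where
\[
A(s,s')=1-ss'\quad\text{in (M4)},\qquad A(s,s')=e^{-\beta\indic{s=s'}}\quad\text{in (M5)}.
\]
If $p_2>0$, let a \emph{link} be a vertex of degree 2. Otherwise $p_1>0$, and $p_k>0$ for some $k\ge3$; a link is then a vertex of degree $k$ with $k-2$ leaves attached. Inserting links in the edges of a pattern gives a new pattern with the same free half-edges.

If we insert $l$ links in an edge and sum over their spins, then $A$ is replaced by $A(\Lambda A)^l$. Here $\Lambda$ is a positive diagonal matrix, which in (M5) is a multiple of the identity. The symmetric matrix $\Lambda^{1/2}A\Lambda^{1/2}$ has a simple eigenvalue $\rho>0$ with a positive eigenvector, and exactly one other eigenvalue $\rho\theta$, where $-1<\theta<0$. (In (M4) it is a $2\times2$ matrix with positive trace and negative determinant. In (M5), $A$ has the eigenvalues $q-1+e^{-\beta}$ and $e^{-\beta}-1$.) Consequently,
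\begin{equation}\label{transfer}
A(\Lambda A)^l=\rho^lA_{\theta^l},\qquad A_y:=(1-y)\,aa^{\mathsf T}+yA,
\end{equation}
for a positive vector $a$, which is constant in (M5).

Let $\Gamma$ have $m$ edges. Let $W_\Gamma(y)$ be the partition function when its $j$th edge has the matrix $A_{y_j}$, and let $R(y):=W_\Gamma(y)/W_\Gamma(0)$. Then $R$ is a multilinear polynomial with uniformly bounded coefficients. It is also bounded below on $[0,1]^m$ by a positive constant. This is clear in (M5). In (M4), it follows by keeping only the states that vanish on $\Gamma$, which carry a fraction of $W_\Gamma(0)$ that is bounded below. Hence the functions
\[
\psi_n(y):=\E[Y_0\log R(y)]
\]
are analytic and uniformly bounded on a fixed convex complex neighbourhood of $[0,1]^m$.

Suppose that each $y_j$ belongs to $\Theta:=\{\theta^2,\theta^4,\dots\}$. By \eqref{transfer}, the model with these matrices is the original model with links inserted in $\Gamma$. Moreover, $A_{y_j}$ has positive entries, and if the $j$th edge is $uv$, then
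\[
\partial_j\log R(y)=\Bigl\langle\frac{(A-aa^{\mathsf T})(\sigma_u,\sigma_v)}{A_{y_j}(\sigma_u,\sigma_v)}\Bigr\rangle .
\]
Lemma~\ref{Lpattern} thus gives $\partial_j\psi_n(y)=c_{y,j}\E Y_0+o(1)$ for $y\in\Theta^m$. Since $\Theta$ accumulates at 0, an analytic function on our neighbourhood is determined by its values on $\Theta^m$. By Montel's theorem and the subsequence argument in (i),
\[
\psi_n(1,\dots,1)=c_\Gamma\E Y_0+o(1)
\]
for a constant $c_\Gamma$. The same holds for $\Gamma'$.

Now $\beta X=\log W_\Gamma(0)+\log R(1,\dots,1)$. In $W_\Gamma(0)$, the edges of $\Gamma$ only give a factor $a(\sigma_v)$ for each of their half-edges at $v$. Hence $W_{\Gamma'}(0)=W_\Gamma(0)$ if the degrees agree, and in (M5) their ratio is in any case a constant. This proves \eqref{local} in these cases.

It remains to treat (M4) when all $p_k>0$ and the degrees differ. We then define $W_\Gamma(y)$ instead by giving each vertex $v$ of $\Gamma$ the fugacity $\lambda y_v$. Up to a constant factor, attaching $l$ new leaves to $v$ gives $y_v=(1+\lambda)^{-l}$. Again $R$ is multilinear with bounded coefficients, $R\ge1$ on the unit cube, and $\partial_v\log R=\gib{\sigma_v}/y_v$. The same argument applies, and $W_\Gamma(0)=W_{\Gamma'}(0)$ since zero fugacities delete the vertices of the pattern.
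\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{Spf1}

Let $Z:=(\bX-\E\bX)/\sqrt n$ for $\ggnd$, and let $Y$ be given by \eqref{Y}.

\begin{lemma}\label{Lstein}
Under the assumptions of Theorem~\ref{T1}, for every $t\in(0,t_0)$ there is a number $V(t)$ such that
\begin{equation}\label{stein}
\E[Z\,T_tZ]\to V(t),\qquad \E[Y\,T_tZ]=\ii\xi V(t)\E Y+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Fix $t\in(0,t_0)$, and let $F_n$ be an admissible sequence of possible values of $F_t$. The \emph{kind} $\kappa$ of an item $z$ that can be added to $F_n$ is the isomorphism class of the one or two blocks that it meets, with $z$ indicated. We call $\kappa$ typical if $z$ is an edge between two different typical blocks, or a vertex mark in a typical block. We claim that for each typical $\kappa$ there is a constant $\delta_\kappa$ such that, for $z$ of kind $\kappa$,
\begin{equation}\label{grad}
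\nabla_z\bX=\delta_\kappa+o(1),\qquad
\sqrt n\,\nabla_zY=\ii\xi\delta_\kappa Y(F_n)+o(1).
\end{equation}

Let $z$ be an edge $ab$. Couple completions $\omega$ of $F_n$ and $\omega'$ of $F_n+z$ by a switching, as in Section~\ref{Sexp}. Condition on the partners $a'$ and $b'$, and on the marks of $aa'$, $bb'$ and $a'b'$. By \eqref{adm}, the isomorphism class of these data has a limit distribution, which is concentrated on the case that $a,a',b,b'$ lie in four different typical blocks. In that case, $\omega$ and $\omega'$ are as in Lemma~\ref{Llocal}, with patterns that consist of two trees each and have the same degrees. Furthermore,
\[
\sqrt n\bigl(Y(\omega')-Y(\omega)\bigr)=\ii\xi Y(\omega)\bigl(\bX(\omega')-\bX(\omega)\bigr)+O(n^{-1/2}).
\]
The conditional mean of $Y(\omega)$ is $Y(F_n)+O(n^{-1/2})$, since only two further items of $\omega$ have been fixed. We apply \eqref{local}, both with the given $\xi$ and with $\xi=0$, and average over the conditioning. As $\bX(\omega')-\bX(\omega)$ is bounded, this proves \eqref{grad}. If $z$ is a vertex mark, Lemma~\ref{Llocal} applies directly.

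By \eqref{adm}, the total rate of the items of kind $\kappa$ is $nr_\kappa+o(n)$ for some constant $r_\kappa$. The total rate of all items is $n\sum_\kappa r_\kappa+o(n)$, where the sum is over the typical kinds. The left-hand sides in \eqref{grad} are uniformly bounded and depend on $z$ only through its kind. Hence, with $v(t):=\sum_\kappa r_\kappa\delta_\kappa^2$,
\begin{align*}
\sum_zr_t(F_n,z)(\nabla_zZ)^2&=v(t)+o(1),\\
\sum_zr_t(F_n,z)\,\nabla_zY\,\nabla_zZ&=\ii\xi v(t)Y(F_n)+o(1).
\end{align*}
These estimates then hold in probability for $F_t$, and by boundedness also in the mean. We insert them in \eqref{cov} and integrate over time. Dominated convergence, \eqref{Tt} and $Z(F_0)=0$ give \eqref{stein} with $V(t)=\int_0^tv(s)\,ds$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Consider first $\ggnd$. By Lemma~\ref{Lsmall} and the first part of \eqref{stein}, for every $\eta>0$ the sequence $\E Z^2$ is within $C\eta+o(1)$ of a constant. So $\E Z^2$ converges, say to $\bar\gamma^2$.

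The variable $U:=Y-\ii\xi(\E Y)Z$ is bounded in $L^2$, and \eqref{stein} shows that $\E[U\,T_tZ]\to0$ for $t<t_0$. By Lemma~\ref{Lsmall} again, $\E[UZ]\to0$. Since $Y$ equals $e^{\ii\xi Z}$ times a constant of modulus 1, this says that the characteristic function $\chi_n$ of $Z$ satisfies
\[
\chi_n'(\xi)+\bar\gamma^2\xi\chi_n(\xi)\to0
\]
for every $\xi$. The left-hand side is uniformly bounded on compact sets. Multiplying by $e^{\bar\gamma^2\xi^2/2}$ and integrating, we obtain $\chi_n(\xi)\to e^{-\bar\gamma^2\xi^2/2}$. Thus \eqref{clt} holds for $\bX$.

By \eqref{coarse}, refining the partition makes $Z$ arbitrarily close to $(X-\E X)/\sqrt n$ in $L^2$, uniformly in $n$. Hence the numbers $\bar\gamma$ converge to some $\gamma$, and \eqref{clt} holds for $X$. By interlacing two sequences of degree sequences, we see that $\gamma$ depends on them only through $D$.

We pass to $\gnd$ as in \cite{Jswitch}. Use the coupling in (K2), with the same weights on common sites. Then $X(\gnd)-X(\ggnd)=\Op(1)$, and so
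\[
\bigl(X(\gnd)-\E X(\ggnd)\bigr)/\sqrt n\dto N(0,\gamma^2).
\]
By \eqref{clt}, $(X-\E X)^2/n$ is uniformly integrable for $\ggnd$. By (K1), this remains true after conditioning on simplicity. Thus the first two moments converge in the last display, and \eqref{clt} follows for $\gnd$.

It remains to show $\gamma>0$ in (M1)--(M3). Given the graph $G$, let $f_j(s):=\E(X\mid G,w_j=s)$. By independence of the weights,
\[
\Var(X\mid G)\ge\sum_j\Var\bigl(f_j(w_j)\mid G\bigr),
\]
and $f_j'(s)$ is the conditional mean of $\gib{x_j}$. Fix $k\ge1$ with $p_k>0$, and let $u$ be a vertex of degree $k$ without loops. Let the site $j$ be $u$ in (M1), and an edge at $u$ otherwise. The \emph{competing} weights are those of the neighbours of $u$ in (M1), and those of the other edges at $u$ otherwise.

For $s>0$, the absolute values of the competing weights have sum less than $s/2$ with probability bounded below by a positive function of $s$ and $k$. On this event, $\gib{x_j}$ is at least $1$, $\frac12$ and $\tanh(\beta s/2)$ in the three models, as is seen by changing the state at $u$. The complement of the event contributes a nonnegative amount to $f_j'(s)$. In (M1) and (M2) this is because $x_j\ge0$. In (M3), given the absolute values of the competing weights, the mean of $X$ is convex in $s$, and it is even since we may reverse $\sigma_u$ and the signs of all weights at $u$. It follows that the variance of $f_j(w_j)$ is bounded below by a positive constant. The expected number of such sites is $\Theta(n)$, so $\gamma>0$.
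\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Define $c_n$ by $1-e^{-c_n/n}=c/n$. Consider the multigraph with independently $\Po(c_n/n)$ edges between each pair of vertices and $\Po(c_n/2n)$ loops at each vertex. Deleting loops and repeated edges gives $G(n,c/n)$ and changes $X$ by $O(1)$ in $L^2$. So it suffices to treat this multigraph. Given its degrees, it is a configuration model, and the degrees satisfy \eqref{deg} in probability with $D\sim\Po(c)$.

We expose the items as before, but now $F_t$ does not reveal the degrees. Given $F_t$, the remaining edges form an independent Poisson multigraph with all intensities multiplied by $1-t$. We use this to define $f(F)$ and $\nabla_zf$ at time $t$. New edges appear at constant rates, and \eqref{cov} is the usual covariance formula for the resulting jump martingales. We still have $\nabla_z\bX=O(1)$, so the analogues of \eqref{coarse} and \eqref{tail} hold. Moreover, $T_sT_t=T_{st}$ exactly. Hence Lemma~\ref{Lsmall} holds for $\bX$.

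We next check \eqref{grad}. Attach to $F_t$ the half-edges of the unexposed edges. This gives the system of Section~\ref{Sblocks} for the random degree sequence, so it satisfies \eqref{adm} in probability. Adding an edge between two given tree components of $F_t$, or adding a vertex mark, replaces a pattern $\Gamma$ by a pattern $\Gamma'$ with the same free half-edges. Since all $p_k>0$, Lemma~\ref{Llocal} applies. The numbers of free half-edges at the vertices of $\Gamma$ are independent of $F_t$ and converge to independent $\Po((1-t)c)$ variables. Conditioning on them changes the mean of $Y$ by $o(1)$, since they are independent of the edges that do not meet $\Gamma$. Averaging over them gives \eqref{grad} in probability, with kinds defined by the components of $F_t$. The proofs of \eqref{stein} and \eqref{clt} now proceed as above.

The proof that $\gamma>0$ in (M1)--(M3) is unchanged. In (M4) and (M5), adding an edge never increases $X$, and it decreases $X$ by a positive constant if the endpoints are distinct and isolated. By Mecke's formula for Poisson processes, the covariance of $X$ and the number of edges is therefore at most $-c'n$ for some $c'>0$. The number of edges has variance $O(n)$, so the Cauchy--Schwarz inequality gives $\gamma>0$.
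\end{proof}

\section{Proofs of Theorems \ref{T3} and \ref{T4}}\label{Spf2}

\begin{proof}[Proof of Theorem~\ref{T3}]
It suffices to treat $\ggnd$. The result for $\gnd$ then follows by (K1), and for $G(n,c/n)$ by conditioning on the degrees.

Since the degrees in $T$ are prescribed, each vertex lies in $O(1)$ embeddings. If some prescribed degree $k$ has $p_k=0$, there are thus $o(n)$ embeddings, and the limit is 0.

Otherwise, fix $t\in(0,t_0)$, and condition on the graph, the weights and the Gibbs sample. Say that an embedding is \emph{selected} if its image is a block of $F_t$. By (K3), all but $\op(n)$ embeddings are induced. Each induced embedding is selected with the same probability $p_T>0$, which does not depend on $n$. Each selection event is independent of all but $O(1)$ others. By Chebyshev's inequality, the sum of $g$ over the selected embeddings is $p_T$ times the full sum, plus $\op(n)$.

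The sum over the selected embeddings is a finite linear combination of statistics $S$ as in Lemma~\ref{Lself}. That lemma, applied conditionally on $F_t$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
By (K1), it suffices to consider the configuration model. There are no marks. Let $Z:=(f_n-\E f_n)/\sqrt n$. Exposing the edges one at a time, we see from Azuma's inequality that $Z^2$ is uniformly integrable. By Lemma~\ref{Lsmall}, it is therefore enough to show that $\E|T_tZ|\to0$ for every sufficiently small fixed $t$. In this proof, $C$ depends only on $d$.

Let $e(\tau)$ be the number of edges in a block of type $\tau$. Two values $F,F'$ of the exposure process can be relabelled so that their common blocks coincide. We can then pass from one to the other by deleting and adding the remaining edges. Since $f_n$ is invariant and $|\nabla_zf_n|\le L$,
\begin{equation}\label{census}
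|f_n(F)-f_n(F')|\le L\sum_\tau e(\tau)\,|N_\tau(F)-N_\tau(F')| .
\end{equation}

Condition on the multigraph $G$, and write $N_\tau:=N_\tau(F_t)$. The block of a given vertex has exactly $m$ edges with probability at most $(Ct)^m$. The expected number of cycles of length $l$ in $G$ is at most $C^l$. Hence the expected number of vertices whose ball of radius $m+1$ contains a cycle is at most $C^m$. For small $t$, it follows that the blocks that are not trees have $O(1)$ edges in expectation.

Let $\tau$ be a tree type with $m\ge1$ edges; there are at most $C^m$ such types. Then $(m+1)N_\tau$ is a sum of indicators, one for each vertex. Given $G$, each indicator has mean at most $(Ct)^m$ and is independent of all but $C^m$ others. Its mean is $(m+1)\pi_\tau$ if the ball of radius $m+1$ is a tree. Thus
\[
\E\bigl|\E(N_\tau\mid G)-n\pi_\tau\bigr|\le(Ct)^m,\qquad \Var(N_\tau\mid G)\le n(Ct)^m .
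\]
For small $t$ and any fixed $K$, we obtain
\begin{equation}\label{large}
\E\sum_{\tau\notin\mathcal T_K}e(\tau)\,|N_\tau-n\pi_\tau|\le2^{-K}\sqrt n+O(1),
\end{equation}
where $\mathcal T_K$ is the set of tree types with at most $K$ edges.

With probability $1-o(1)$, all but $n^{1/4}$ balls of radius $4K+4$ in $G$ are trees. Along any sequence of such $G$, the vector $\bigl((N_\tau-n\pi_\tau)/\sqrt n\bigr)_{\tau\in\mathcal T_K}$ has conditional mean tending to 0. Its conditional covariance matrix tends to a limit determined by the infinite $d$-regular tree. By the central limit theorem for bounded variables with a dependency graph of bounded degree \cite{Jdep}, the vector converges in distribution to a normal vector that does not depend on the sequence. Its second moments are bounded. Hence, for any two such graphs $G$ and $G'$, the two vectors can be coupled with mean distance $o(1)$, uniformly in $G$ and $G'$.

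Take independent copies $G,G'$ and use this coupling when both are as above. The remaining cases contribute $o(1)$ by uniform integrability. Then \eqref{census} and \eqref{large} give
\[
\limsup_{n\to\infty}\E|T_tZ(G)-T_tZ(G')|\le2L\cdot2^{-K}.
\]
Since $K$ is arbitrary and $\E T_tZ=0$, we conclude that $\E|T_tZ|\to0$.
\end{proof}

\section{Applications}\label{Sapp}

\begin{example}
Give the vertices of $G(n,c/n)$, or of a random $d$-regular graph, independent exponential weights. This is the model of Gamarnik, Nowicki and Swirszcz \cite{GNS}. For every $c>0$ and every $d\ge2$, the maximum weight of an independent set is asymptotically normal with variance of order $n$, and the optimal set has a local weak limit. The same holds for the maximum cut with uniform or exponential edge weights.
\end{example}

\begin{example}
Let $i(G)$ be the number of independent sets in $G$. Theorem~\ref{T2} for (M4) with $\lambda=1$ shows that for every $c>0$,
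\[
\frac{\log i(G(n,c/n))-\E\log i(G(n,c/n))}{\sqrt n}\dto N(0,\gamma_c^2),
\]
where $\gamma_c>0$.
\end{example}

\begin{example}
Model (M3) with normal weights is the Viana--Bray spin glass on $G(n,c/n)$, and the Bethe lattice spin glass on a random regular graph. In both, the free energy at every temperature, and the ground state energy, have Gaussian fluctuations of order $\sqrt n$. This confirms the prediction discussed in \cite{PR} for these models.
\end{example}

\begin{example}
The independence number, the domination number, the maximum cut and the minimum bisection change by at most 2 under a switching. By Theorem~\ref{T4}, each has variance $o(n)$ in a random $d$-regular graph, for every fixed $d\ge2$. For the independence number and sufficiently large $d$, Ding, Sly and Sun \cite{DSS} proved the much stronger result that the fluctuations are $\Op(1)$. Theorem~\ref{T4} also shows that on regular graphs, \eqref{clt} holds for (M4) and (M5) with $\gamma=0$.
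\end{example}

\end{document}
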